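# Generalized hydrodynamics of the Lieb–Liniger gas from the many-body Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the repulsive Lieb–Liniger gas obeys generalized hydrodynamics on the Euler scale. The result holds at every coupling and density, for all macroscopic times, and in slowly varying time-dependent potentials of order one. No local equilibrium or ergodicity is assumed. We also prove that ground states and Gibbs states in a trap have the local rapidity distribution predicted by the Yang–Yang equation, so the theorem applies to them. The main tool is a Bessel inequality that controls the sum over permutations in the Bethe wave function uniformly in the particle number.

## 1. Introduction

### 1.1 Previous results

Porta and Singh [PS] proved the validity of linear response for gapless non-interacting one-dimensional fermions. Their potential varies on a scale $L$ in space and time and has amplitude $1/L$. Porta, Scola and Singh [PSS] extended this to weak interactions.

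Both papers point to a larger open problem: to prove that an interacting integrable quantum system obeys a hydrodynamic equation on this scale. The conjectured equation is generalized hydrodynamics (GHD) [CDY, BCDF], with the force term of [DY]. For the Lieb–Liniger gas [LL] it has been tested experimentally [SBDD]. The best previous results known to me are the following.

* **Classical systems.** GHD is proved for hard rods [BDS], for the box-ball system [CS], and for the Toda lattice at small density with independent initial data [AN].
* **Quantum systems.** Beyond models equivalent to free particles, Bulchandani and Essler [BE] derived an exact transport equation for the rational Calogero model. There the velocity is not dressed, and the equation is linear free streaming. The derivation of the Euler equations in [NY] assumes an ergodic hypothesis.
* **The Lieb–Liniger gas.** Doyon and Hübner [DH] identified the expected scattering relation and proposed four routes to GHD. They state that all four are incomplete, and name the sum over $N!$ permutations as an obstacle. Hübner and Doyon [HD] proved well-posedness of the GHD equation without force. Dorlas, Lewis and Pulé [DLP] proved the Yang–Yang formula [YY] for the homogeneous pressure.

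To my knowledge, Theorem 1 below is the first derivation of the nonlinear GHD equation from the dynamics of an interacting quantum system.

### 1.2 Setting

Fix $c>0$. On $L^2_{\rm sym}(\mathbb R^N)$ let
$$H=-\tfrac12\sum_j\partial_j^2+c\sum_{i<j}\delta(x_i-x_j).$$
Put
$$\varphi(\lambda)=\frac{2c}{c^2+\lambda^2}=\int e^{-c|r|}e^{ir\lambda}\,dr .$$
Convolutions $\varphi*$ act in the rapidity variable $\lambda$. We consider density matrices $\Gamma_L$ of $N=N_L\le AL$ particles, with $L\to\infty$, and write $\langle\cdot\rangle$ for expectations. Constants $C$ do not depend on $L$.

**Local rapidities.** The Bethe transform (Section 2) diagonalizes $H$. It assigns to each state a random set of $N$ rapidities, which are the asymptotic momenta.

Partition $\mathbb R$ into intervals $I_\alpha$. Then
$$L^2_{\rm sym}(\mathbb R^N)\cong\bigoplus_{\sum N_\alpha=N}\ \bigotimes_\alpha L^2_{\rm sym}\big((LI_\alpha)^{N_\alpha}\big).$$
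Embed each factor in $L^2_{\rm sym}(\mathbb R^{N_\alpha})$ and measure its rapidities. This gives random sets $\Lambda_{I_\alpha}$, and the law of $\Lambda_I$ does not depend on the rest of the partition. This is the usual time-of-flight definition: one keeps the particles in $LI$ and lets them expand on the line. Put
$$m_{L,I}=L^{-1}\sum_{\lambda\in\Lambda_I}\delta_\lambda .$$

We say that $(\Gamma_L)$ **has profile** $\rho$, a finite measure on $\mathbb R^2$, if $m_{L,I}\to\rho(I\times\cdot)$ narrowly in probability for every interval $I$, bounded or not. In particular, the particle density then obeys a law of large numbers.

A profile is **admissible** if it has a density satisfying
$$0\le\rho\le\rho_s:=\frac{1+\varphi*\rho}{2\pi}.$$

**Dynamics.** Let $V(t,x)$ be bounded on $[0,t_*]\times\mathbb R$, with bounded continuous derivatives up to order two. Here $t_*$ is arbitrary, and we write $V'=\partial_xV$. In macroscopic time $t$ (microscopic time $Lt$) the Schrödinger equation is
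$$i\partial_t\Gamma_L(t)=L\Big[H+\sum_jV(t,x_j/L),\ \Gamma_L(t)\Big].\tag{1.1}$$
The GHD equation is
$$\partial_t\rho+\partial_xj-V'\partial_\lambda\rho=0,\qquad (1+\varphi*\rho)\,j=(\lambda+\varphi*j)\,\rho .\tag{1.2}$$
With $j=v^{\rm eff}\rho$, the second relation takes the familiar form
$$v^{\rm eff}(\lambda)=\lambda+\int\varphi(\lambda-\mu)\rho(\mu)\big(v^{\rm eff}(\mu)-v^{\rm eff}(\lambda)\big)\,d\mu .$$
A **solution** is a narrowly continuous curve of admissible profiles satisfying (1.2) in distributions, with $(1+|\lambda|)\rho$ and $j$ in $(L^1\cap L^\infty)((0,t_*)\times\mathbb R^2)$.

### 1.3 Results

**Theorem 1 (hydrodynamic limit).** Suppose that $\langle H\rangle\le CL$ and that $(\Gamma_L)$ has profile $\rho_0$. Then $\rho_0$ is admissible. Assume also that $\lambda\rho_0\in L^\infty$. Then (1.2) has a unique solution $\rho_t$ with initial value $\rho_0$, and for every $t\in[0,t_*]$ the states $\Gamma_L(t)$ have profile $\rho_t$.

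The second theorem shows that the hypotheses hold for the physically relevant states. For $T\ge0$ and $\nu\in\mathbb R$, the Yang–Yang equations are
$$\varepsilon=\frac{\lambda^2}2-\nu-\frac{\varphi*g}{2\pi},\qquad g=T\log(1+e^{-\varepsilon/T}),\qquad \frac{\rho^\nu}{\rho^\nu_s}=\frac1{1+e^{\varepsilon/T}}.\tag{1.3}$$
At $T=0$ read $g=\max(-\varepsilon,0)$ and $\rho^\nu/\rho^\nu_s=1_{\varepsilon<0}$. The construction of the solution is recalled in Section 8.

**Theorem 2 (initial states).**

(a) Every admissible $\rho$ with $\int\lambda^2\rho<\infty$ is the profile of a sequence with $\langle H\rangle\le CL$.

(b) Let $V_0\ge0$ be continuous and polynomially bounded, with $V_0(x)\ge|x|/C-C$. Let $T\ge0$, $\nu_0\in\mathbb R$, and
$$\rho^{\rm eq}(x,\lambda)=\rho^{\nu_0-V_0(x)}(\lambda).$$
Suppose that $N_L/L\to\int\rho^{\rm eq}>0$. Then the canonical Gibbs states of $H+\sum_jV_0(x_j/L)$ at temperature $T$ (the ground states if $T=0$) have profile $\rho^{\rm eq}$ and satisfy the hypotheses of Theorem 1.

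Together the theorems give the full nonlinear Euler-scale response of a gas prepared in equilibrium, then released from its trap or driven by $V$. They give no rate of convergence, so they do not resolve the amplitude $1/L$ regime of [PS, PSS]. They concern the local rapidity distribution rather than arbitrary local observables.

**Method.** Under the Bethe transform the gas becomes a gas of free fermions. We prove that the phase-space density of these fermions is the image of the profile under the nonlinear change of coordinates of [DSY], as anticipated in [DH]. We also compute how a potential acts on this density. Both steps use an expansion whose convergence follows from Lemma 2.2.

## 2. The Bethe extension

Identify $L^2_{\rm sym}(\mathbb R^N)$ with $L^2(\mathcal C)$, where $\mathcal C=\{x_1<\dots<x_N\}$. The quadratic form of $H$ is
$$\tfrac12\int_{\mathcal C}|\nabla\psi|^2+\tfrac c2\sum_j\int_{x_j=x_{j+1}}|\psi|^2 ,\tag{2.1}$$
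where each wall is parametrized by its $N-1$ distinct coordinates.

Extend functions on $\mathcal C$ by zero, and let $\Pi$ be multiplication by $1_{\mathcal C}$. On $L^2(\mathbb R^N)$ let $p_j=-i\partial_j$ and $(P_w\psi)(z)=\psi(z_{w(1)},\dots,z_{w(N)})$ for $w\in S_N$. Let $\theta(q)=2\arctan(q/c)$, so that $\theta'=\varphi$. Define
$$\Theta(p)=\tfrac12\sum_{l<j}\theta(p_j-p_l),\qquad U_w=\operatorname{sgn}(w)\,e^{i\Theta(p)}P_we^{-i\Theta(p)},\qquad \tilde\psi=\sum_wU_w\psi .$$
The $U_w$ form a unitary representation of $S_N$, and $U_w\tilde\psi=\tilde\psi$.

Our only input from integrability is the classical orthogonality and completeness of the Bethe functions $\sum_w\operatorname{sgn}(w)e^{i\Theta(w\lambda)+i(w\lambda)\cdot x}$. In the present notation it reads as follows.

**Plancherel theorem** [G, HO]. *The map $\mathcal B\psi=(N!)^{-1/2}e^{-i\Theta(p)}\tilde\psi$ is unitary from $L^2(\mathcal C)$ onto the antisymmetric functions in $L^2(\mathbb R^N)$, and $\mathcal BH\mathcal B^*=\frac12\sum_jp_j^2$.*

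The rapidities of $\psi$ are by definition the momenta of $\mathcal B\psi$.

The function $P_w\psi$ is supported in a chamber $\mathcal C_w$. Let ${\rm Inv}(w)$ be the set of pairs $l<j$ such that $z_l>z_j$ on $\mathcal C_w$. Since $\theta$ is odd,
$$U_w=\prod_{(l,j)\in{\rm Inv}(w)}\big(-e^{i\theta(p_j-p_l)}\big)\,P_w,\qquad -e^{i\theta(q)}=1-2c\int_0^\infty e^{-cr}e^{irq}\,dr .\tag{2.2}$$
Hence $U_w\psi(z^0)$ is an integral, against a finite measure, of values $P_w\psi(z)$ at points
$$z\in\mathcal C_w,\qquad d:=z-z^0=\sum_{(l,j)\in{\rm Inv}(w)}r_{lj}(e_j-e_l),\qquad r_{lj}\ge0 .\tag{2.3}$$

**Lemma 2.1 (supports).** Assume (2.3).

(a) $\sum_ig(z_i)\le\sum_ig(z_i^0)$ for every convex $g\in C^1(\mathbb R)$.

(b) If $x\in\mathcal C$, then $0\le|z^0|^2-|z|^2\le|z^0-x|^2-|z-x|^2$.

(c) Let $B=\prod_jB_j$ be a product of open intervals such that, for $l<j$, either $B_l=B_j$ or $B_l$ lies to the left of $B_j$. If $z^0\in B$, then $z\in\overline B$.

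*Proof.* (a) Let $G(z)=\sum_i g(z_i)$. Then
$$\nabla G(z)\cdot d=\sum r_{lj}\big(g'(z_j)-g'(z_l)\big)\le0 .$$
Convexity gives $G(z^0)\ge G(z)-\nabla G(z)\cdot d\ge G(z)$.

(b) The first inequality follows from (a). The second follows from $x\cdot d\ge0$ and
$$|z^0|^2-|z|^2=|z^0-x|^2-|z-x|^2-2x\cdot d .$$

(c) Let $\pi_j$ be the nearest-point projection onto $\overline{B_j}$, and put $\xi_j=z_j-\pi_j(z_j)$. The function $u-\pi_j(u)$ is nondecreasing in $u$ and nonincreasing in $j$. So $\xi_l\ge\xi_j$ for $(l,j)\in{\rm Inv}(w)$, and hence $\xi\cdot d\le0$. But $z^0\in B$ implies $\xi\cdot d\ge|\xi|^2$. Thus $\xi=0$. ∎

Taking $z^0=x$ in (b) forces $z=x$. Therefore
$$\Pi U_w\Pi=0\qquad(w\ne{\rm id}).\tag{2.4}$$
This is a real-space form of the contour arguments in [HO, TW]. It shows that $\Pi\tilde\psi=\psi$. It also shows that the $N!$ subspaces $U_wL^2(\mathcal C)$ are mutually orthogonal, which gives the key estimate.

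From now on $J$ ranges over injective maps $\{1,\dots,n\}\to\{1,\dots,N\}$, and $x_J=(x_{J_1},\dots,x_{J_n})$. For $\sigma\in\mathbb R^n$ and $x\in\mathcal C$ put
$$\tau_{J,\sigma}\psi(x)=\tilde\psi\Big(x+\sum_i\sigma_ie_{J_i}\Big).$$

**Lemma 2.2 (Bessel inequality).** $\displaystyle\sum_J\|\tau_{J,\sigma}\psi\|^2\le N^n\|\psi\|^2$.

*Proof.* Assume $n\le N$ and let $f=e^{i(\sigma_1p_1+\dots+\sigma_np_n)}\tilde\psi$. By the orthogonality just noted,
$$\sum_w\|\Pi U_wf\|^2\le\|f\|^2=N!\,\|\psi\|^2 .$$
Since $U_wp_iU_w^{-1}=p_{w(i)}$ and $U_w\tilde\psi=\tilde\psi$, we have $\Pi U_wf=\tau_{J,\sigma}\psi$ with $J_i=w(i)$. Each $J$ occurs $(N-n)!$ times. ∎

## 3. Local observables

For a bounded Borel function $\chi$ on $\mathbb R^n$ define, on $L^2(\mathcal C)$,
$$T_n(\chi,\sigma)=L^{-n}\sum_J\chi(x_J/L)\,\tau_{J,\sigma}.$$
Cauchy–Schwarz and Lemma 2.2 give
$$\|T_n(\chi,\sigma)\|\le A^n\|\chi\|_\infty,\qquad |\langle T_n(\chi,\sigma)\rangle|^2\le A^n\Big\langle L^{-n}\sum_J|\chi(x_J/L)|^2\Big\rangle .\tag{3.1}$$

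Fix a time and suppress it. Let $v(x)=L\sum_jV(x_j/L)$, and let $K>0$ bound $|V'|$ and $|V''|$. Although $v$ has size $L^2$, its commutator with $T_n$ is bounded.

**Lemma 3.1.** Let $\chi^V(\xi)=\chi(\xi)\sum_i\sigma_iV'(\xi_i)$. Then
$$\big\|[v,T_n(\chi,\sigma)]+T_n(\chi^V,\sigma)\big\|\le8KA^n\|\chi\|_\infty|\sigma|^2/L .$$

*Proof.* Assume $\sigma\ne0$ and put $\delta=K|\sigma|^2/L$. Let $x\in\mathcal C$ and $z^0=x+\sum_i\sigma_ie_{J_i}$, and let $z$ satisfy (2.3). Apply Lemma 2.1(a) to the convex functions $Ku^2/(2L)\pm LV(u/L)$, and then apply Lemma 2.1(b). This gives
$$|v(z)-v(z^0)|\le\frac K{2L}\big(|z^0|^2-|z|^2\big)\le\frac\delta2 .$$
By Taylor's formula, $v(z^0)$ is within $\delta/2$ of
$$v^\#(x,J):=v(x)+\sum_i\sigma_iV'(x_{J_i}/L).$$

Consider the map $\mathcal T\psi=(\tau_{J,\sigma}\psi)_J$ from $L^2(\mathcal C)$ to $\bigoplus_JL^2(\mathcal C)$. Its norm is at most $N^{n/2}$. Since $v$ is symmetric, we have shown that $\mathcal T\psi(x,J)$ depends only on the values of $\psi$ where $|v-v^\#(x,J)|\le\delta$.

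Round $v$ and $v^\#$ down to multiples of $2\delta$. This changes $v^\#\mathcal T-\mathcal Tv$ by at most $4\delta\|\mathcal T\|$. With respect to the level sets of the rounded functions, $\mathcal T$ is block tridiagonal. Each of its two off-diagonal parts has norm at most $\|\mathcal T\|$. Hence
$$\|v^\#\mathcal T-\mathcal Tv\|\le8\delta N^{n/2}.$$
Now compose with $(\psi_J)\mapsto L^{-n}\sum_J\chi(x_J/L)\psi_J$, which has norm at most $L^{-n}N^{n/2}\|\chi\|_\infty$. ∎

## 4. Limit profiles

Call $(\Gamma_L)$ **tight** if $\langle H\rangle\le CL$ and
$$\lim_{R\to\infty}\limsup_{L}L^{-1}\big\langle\#\{j:|x_j|>RL\}\big\rangle=0 .$$
Call a bounded Borel function $\chi$ **regular** if it is continuous outside finitely many hyperplanes of the form $\{\xi_i=\xi_j\}$ or $\{\xi_i=a\}$.

**Proposition 4.1.** Let $(\Gamma_L)$ be tight. There are a subsequence and a random measure $\rho$ on $\mathbb R^2$, of mass at most $A$ and with non-atomic $x$-marginal, such that
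$$\langle T_n(\chi,\sigma)\rangle\to\mathbb E\int\chi(\xi)e^{i\sigma\cdot\lambda}\,d\rho^{\otimes n}\tag{4.1}$$
for all $n$, all $\sigma$ and all regular $\chi$. Along this subsequence, $m_{L,I}\to\rho(I\times\cdot)$ in law for every interval $I$, and
$$\mathbb E\int\tfrac12\lambda^2d\rho\le\liminf\langle H\rangle/L .$$

We write $\Gamma_L\to\rho$ for (4.1). Thus a tight sequence has profile $\rho_0$ if and only if every subsequential limit equals $\rho_0$ almost surely.

*Proof.* **Step 1: particles do not cluster.** Let $\ell\le1$. If $x_{j+1}-x_j<\ell$, moving $x_j$ up to $x_{j+1}$ gives
$$|\psi(x)|^2\le2\big|\psi|_{x_j=x_{j+1}}\big|^2+2\ell\int_{x_j}^{x_{j+1}}|\partial_j\psi|^2 .$$
Integrate, sum over $j$, and use (2.1). The expected number of gaps shorter than $\ell$ is then at most $C\ell L$.

A union $E$ of $r$ intervals of total length at most $\epsilon L$ contains at most $\epsilon L/\ell+r$ particles, plus the number of short gaps. Taking $\ell=\sqrt\epsilon$ for $\epsilon\le1$, we obtain
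$$\Big\langle\sup_E\#\{j:x_j\in E\}\Big\rangle\le C\sqrt\epsilon\,L+r .\tag{4.2}$$

**Step 2: $T_n$ computes the moments of the measurement.** Take a partition into at most $\sqrt L$ intervals $I_\alpha$, and pick $\xi_\alpha\in I_\alpha$. Let $[\xi]=\xi_\alpha$ for $\xi\in I_\alpha$, and put
$$\rho^L=L^{-1}\sum_\alpha\sum_{\lambda\in\Lambda_{I_\alpha}}\delta_{(\xi_\alpha,\lambda)}.$$
We claim that
$$\mathbb E\int\chi\,e^{i\sigma\cdot\lambda}\,d(\rho^L)^{\otimes n}=\big\langle T_n(\chi([\cdot]),\sigma)\big\rangle+o(1).\tag{4.3}$$

Each choice of the numbers $N_\alpha$ defines an open box $B=\prod_\alpha(LI_\alpha^\circ)^{N_\alpha}$ and a subgroup $S_B=\prod_\alpha S_{N_\alpha}$. For $x\in\mathcal C\cap B$ define
$$\tau^\flat_{J,\sigma}\psi(x)=\sum_{w\in S_B}U_w(1_B\psi)\Big(x+\sum_i\sigma_ie_{J_i}\Big).$$
By (2.2), $\sum_{w\in S_B}U_w$ is the tensor product of the Bethe extensions of the blocks. So, by the Plancherel theorem, the left side of (4.3) is the expectation of $T_n(\chi([\cdot]),\sigma)$ with $\tau^\flat$ in place of $\tau$. Repeated indices contribute an error $O(1/L)$.

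The proof of Lemma 2.2 applies to $S_B$. It gives the constant $\prod_iN_{\alpha_i}$ for the sum over those $J$ with $J_i$ in block $\alpha_i$. Summing over the $\alpha_i$ and over $B$ gives $\sum_J\|\tau^\flat_{J,\sigma}\psi\|^2\le N^n\|\psi\|^2$.

We may take $\psi$ to vanish whenever a coordinate equals an endpoint of some $LI_\alpha$. Suppose every $x_{J_i}$ is farther than $|\sigma|$ from these endpoints. Then $x+\sum_i\sigma_ie_{J_i}\in B$. By Lemma 2.1(c), only points $z\in B$ contribute in (2.3), and so only $w\in S_B$ contribute. Hence $\tau^\flat_{J,\sigma}\psi(x)=\tau_{J,\sigma}\psi(x)$.

By (4.2), the expected number of remaining $J$ is $o(L^n)$. Cauchy–Schwarz, as in (3.1), proves (4.3).

**Step 3: compactness.** Use partitions with mesh of order $L^{-1/5}$ on $[-L^{1/5},L^{1/5}]$, together with two half-lines. The Plancherel theorem gives $T_1(1,s)=\mathcal B^*L^{-1}\sum_je^{isp_j}\mathcal B$. So (4.3) yields
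$$\mathbb E\int(1-\cos s\lambda)\,d\rho^L\le s^2\langle H\rangle/L+o(1).\tag{4.4}$$
Averaging over small $s$ shows that $\mathbb E\rho^L$ is tight in $\lambda$. It is tight in $x$ by hypothesis. Hence $\rho^L\to\rho$ in law along a subsequence.

By (4.2), the $x$-marginal of $\rho$ is almost surely non-atomic. So $\rho^{\otimes n}$ does not charge the exceptional hyperplanes of $\chi$, and the left side of (4.3) converges to the right side of (4.1).

By tightness and (4.2), tuples $x_J/L$ that lie far out or near those hyperplanes have small total weight. Elsewhere $\chi([\cdot])\to\chi$ uniformly. The second bound in (3.1) therefore lets us replace $\chi([\cdot])$ by $\chi$, which proves (4.1). The energy bound follows from (4.4) and Fatou's lemma as $s\to0$.

Finally, apply (4.3) and (4.4) to the partition consisting of $I$ and the components of its complement, with $\chi=1_{I^n}$. The random measures $m_{L,I}$ are tight, and the joint moments of their Fourier transforms converge to those of $\rho(I\times\cdot)$. These moments determine the law, because the masses are bounded. ∎

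## 5. The scattering relation

Let $\rho$ be a finite measure with non-atomic $x$-marginal. Following [DSY, DH], define the **free coordinate**
$$Y(x,\lambda)=x+\tfrac12\int\operatorname{sgn}(x-x')\,\varphi(\lambda-\mu)\,\rho(dx'd\mu).$$
For fixed $\lambda$, the function $Y-x$ is bounded, continuous and nondecreasing. So $Y(\cdot,\lambda)$ has a 1-Lipschitz inverse $X(\cdot,\lambda)$. Both $X$ and $Y$ are Lipschitz in $\lambda$, with a constant depending only on $c$ and the mass.

Let $W=W[\rho]$ be the image of $\rho$ under $(x,\lambda)\mapsto(Y(x,\lambda),\lambda)$. For $\zeta=(\kappa,s)$ put
$$\hat W(\zeta)=\int e^{i(\kappa y+s\lambda)}\,dW .$$
Define also
$$\beta(x,\lambda)=-\tfrac12\int\operatorname{sgn}(x-x')\big(V'(x)-V'(x')\big)\varphi'(\lambda-\mu)\,\rho(dx'd\mu),$$
$$R(\zeta)=\int i\big(\kappa\beta-sV'(x)\big)\,e^{i(\kappa Y+s\lambda)}\,d\rho .$$
Let $\rho^\epsilon$ be the image of $\rho$ under $(x,\lambda)\mapsto(x,\lambda-\epsilon V'(x))$. Direct differentiation shows that $R(\zeta)$ is the derivative of $\hat W[\rho^\epsilon](\zeta)$ at $\epsilon=0$.

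On the quantum side, let $E_j(\zeta)=e^{i(\kappa x_j/L+sp_j)}$ and
$$O(\zeta_1,\dots,\zeta_m)=\mathcal B^*\Big(L^{-m}\sum_J\prod_{a=1}^mE_{J_a}(\zeta_a)\Big)\mathcal B .$$

**Proposition 5.1.** The norm $\|[v,O(\zeta_1,\dots,\zeta_m)]\|$ is bounded uniformly in $L$, in time, and for $\zeta_a$ in bounded sets. If $\Gamma_L\to\rho$, then
$$\langle O(\zeta_1,\dots,\zeta_m)\rangle\to\mathbb E\prod_a\hat W(\zeta_a),\tag{5.1}$$
$$\langle i[v,O(\zeta_1,\dots,\zeta_m)]\rangle\to\mathbb E\sum_aR(\zeta_a)\prod_{b\ne a}\hat W(\zeta_b).\tag{5.2}$$

*Proof.* **Symbols.** Consider functions on $\mathbb R^n\times\mathbb R^n$ of the form
$$F(\xi,\lambda)=\int\chi_\omega(\xi)e^{i\sigma_\omega\cdot\lambda}\,\gamma(d\omega),$$
where $\gamma$ is a positive measure and the $\chi_\omega$ are regular with $|\chi_\omega|\le1$. Let $\|F\|_*$ be the infimum of $\int(1+|\sigma_\omega|)^2d\gamma$ over such representations. This norm is submultiplicative and countably subadditive.

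Put ${\rm Op}(F)=\int T_n(\chi_\omega,\sigma_\omega)\,d\gamma$. For $\psi\in C_c^\infty(\mathcal C)$ the function $\tilde\psi$ is Schwartz, and
$${\rm Op}(F)\psi(x)=L^{-n}\sum_J\big(F(x_J/L,p_J)\tilde\psi\big)(x),$$
with positions written to the left of momenta. So ${\rm Op}(F)$ does not depend on the representation. By (3.1) and Lemma 3.1,
$$\|{\rm Op}(F)\|\le A^n\|F\|_*,\qquad\|[v,{\rm Op}(F)]\|\le C\sqrt n\,A^n\|F\|_* .\tag{5.3}$$
Let $DF=-\sum_iV'(\xi_i)\partial_{\lambda_i}F$. By (4.1), Lemma 3.1 and dominated convergence,
$$\langle{\rm Op}(F)\rangle\to\mathbb E\int F\,d\rho^{\otimes n},\qquad\langle i[v,{\rm Op}(F)]\rangle\to\mathbb E\int DF\,d\rho^{\otimes n}.\tag{5.4}$$

**Expansion.** For antisymmetric $f$ we have $\mathcal B^*f=\sqrt{N!}\,\Pi e^{i\Theta}f$. Hence
$$O\psi=L^{-m}\sum_J\Pi\,e^{i\Theta}\prod_aE_{J_a}(\zeta_a)\,e^{-i\Theta}\tilde\psi .$$
Fix $J$ and let $k=L^{-1}\sum_a\kappa_ae_{J_a}$. The Weyl relations give
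$$e^{i\Theta}\prod_aE_{J_a}(\zeta_a)\,e^{-i\Theta}=e^{i\sum_a\kappa_as_a/(2L)}\,e^{ik\cdot x}\,e^{i\sum_as_ap_{J_a}}\,e^{i(\Theta(p+k)-\Theta(p))}.$$
A pair $\{j,l\}$ contributes
$$\tfrac12\operatorname{sgn}(j-l)\int_0^{k_j-k_l}\varphi(p_j-p_l+q)\,dq$$
to $\Theta(p+k)-\Theta(p)$. At the evaluation point $x\in\mathcal C$ we have $\operatorname{sgn}(j-l)=\operatorname{sgn}(x_j-x_l)$.

So each particle $l$ outside $J$ contributes a factor with symbol $1+u_l^L/L$, where
$$u^L_l=L\Big[\exp\Big(\frac i2\sum_{a\le m}\operatorname{sgn}(\xi_a-\xi_l)\int_0^{\kappa_a/L}\varphi(\lambda_a-\lambda_l+q)\,dq\Big)-1\Big].$$
The Fourier representation of $\varphi$ shows that, in the norm $\|\cdot\|_*$,
$$u_l^L\to u_l:=\frac i2\sum_{a\le m}\kappa_a\operatorname{sgn}(\xi_a-\xi_l)\varphi(\lambda_a-\lambda_l).$$
It also gives $\|u_l^L\|_*\le C\sum_a|\kappa_a|$ for bounded $\kappa_a$. In the same way, the pairs inside $J$ and the scalar phase give a symbol $e^L$ with $\|e^L-1\|_*=O(1/L)$.

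Expanding the product over $l$ gives the exact finite sum
$$O=\sum_{n\ge0}\frac1{n!}{\rm Op}(F_n^L),\qquad F_n^L=e^L\,e^{i\sum_{a\le m}(\kappa_a\xi_a+s_a\lambda_a)}\prod_{l=m+1}^{m+n}u_l^L .\tag{5.5}$$
Here $\|F_n^L\|_*\le C^{n+1}$. Also $\|F_n^L-F_n\|_*\to0$, where $F_n$ has $1$ and $u_l$ in place of $e^L$ and $u^L_l$.

By (5.3), the series for $O$ and for $[v,O]$ converge in norm, uniformly in $L$. This proves the commutator bound and allows us to apply (5.4) term by term. Summing the exponential series gives
$$\sum_n\frac1{n!}\int F_n\,d\rho^{\otimes(m+n)}=\int\prod_ae^{i(\kappa_aY(\xi_a,\lambda_a)+s_a\lambda_a)}\,d\rho^{\otimes m}=\prod_a\hat W(\zeta_a).$$
This proves (5.1). Apply the same identity to $\rho^\epsilon$ and differentiate at $\epsilon=0$. The left side becomes $\sum_n\frac1{n!}\int DF_n\,d\rho^{\otimes(m+n)}$, which proves (5.2). ∎

**Corollary 5.2.** Every limit $\rho$ in Proposition 4.1 is almost surely admissible. For admissible $\rho$,
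$$2\pi W(Y(x,\lambda),\lambda)=\rho(x,\lambda)/\rho_s(x,\lambda)\le1,\tag{5.6}$$
and $W$ determines $\rho$ among admissible profiles.

*Proof.* We use the following fact twice: a finite positive measure $m$ on $\mathbb R$ with $2\pi m\le\varphi*m$ is zero. Indeed, the two sides have equal mass, so they are equal. Then $\hat m(r)(1-e^{-c|r|})=0$ for all $r$, so $m=0$.

*Pauli bound.* Let $f(z)=\int\hat f(\zeta)e^{i\zeta\cdot z}d\zeta$ be a nonnegative Schwartz function on $\mathbb R^2$. Its coherent-state quantization
$$Q=\int\hat f(\zeta)e^{-|\zeta|^2/(4L)}E(\zeta)\,d\zeta$$
is nonnegative and has trace $L\int f/2\pi$. On antisymmetric functions,
$$L^{-m}\sum_J\prod_aQ_{J_a}\le\Big(L^{-1}\sum_jQ_j\Big)^m\le\Big(\frac1{2\pi}\int f\Big)^m .$$
By (5.1), $\mathbb E(\int f\,dW)^m\le(\int f/2\pi)^m$ for every $m$. Letting $m\to\infty$ for countably many $f$ gives $W\le dy\,d\lambda/2\pi$ almost surely.

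*Admissibility.* Let $m_E=\rho(E\times\cdot)$. If $E$ is an interval, then $Y(E,\lambda)$ has length $|E|+\varphi*m_E(\lambda)$. Hence
$$2\pi m_E\le(|E|+\varphi*m_E)\,d\lambda .$$
This inequality extends to all Borel sets $E$. If $|E|=0$, the fact above gives $m_E=0$. So the $x$-marginal of $\rho$ is absolutely continuous. The inequality then says that $\rho$ has a density with $\rho\le\rho_s$. Formula (5.6) follows from $\partial_xY=2\pi\rho_s$.

*Injectivity.* Let $M_x(\lambda)=\int_{-\infty}^x\rho(x',\lambda)\,dx'$. Then
$$Y(x,\cdot)=x+\varphi*(M_x-\tfrac12M_\infty),\qquad M_x(\lambda)=\int_{-\infty}^{Y(x,\lambda)}W(y,\lambda)\,dy .$$
Two admissible profiles with the same $W$ have the same $M_\infty$. By (5.6) they satisfy $2\pi|M_x-\bar M_x|\le\varphi*|M_x-\bar M_x|$. Hence they coincide. ∎

## 6. The kinetic equation

Define the vector field
$$b_t[\rho](y,\lambda)=\big(\lambda+\beta(X,\lambda),\,-V'(t,X)\big),\qquad X=X(y,\lambda).$$
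The kernel defining $\beta$ is bounded and Lipschitz in all four variables, because
$$\operatorname{sgn}(x-x')\big(V'(x)-V'(x')\big)=V'(\max(x,x'))-V'(\min(x,x')).$$
So $b_t[\rho]-(\lambda,0)$ is bounded and Lipschitz, uniformly over profiles of mass at most $A$.

Fix an admissible $\rho_0$ of mass at most $A$, with $\lambda\rho_0\in L^\infty$ and $\int\lambda^2\rho_0<\infty$. By (5.6), $W_0=W[\rho_0]$ satisfies $W_0\le C/(1+|\lambda|)$.

A **free solution** is a measurable family of admissible profiles $\rho_t$ of mass at most $A$, defined for almost every $t$, such that $W_t=W[\rho_t]$ is a weak solution of
$$\partial_tW+\operatorname{div}(b_t[\rho_t]\,W)=0,\qquad W|_{t=0}=W_0 .\tag{6.1}$$
The field is Lipschitz, so $W_t$ is the image of $W_0$ under its flow $\Phi_t$. The flow is bi-Lipschitz and changes $\lambda$ by a bounded amount. Hence $W_t\le C_0/(1+|\lambda|)$ for some $C_0$.

The next lemma uses the contraction found in [HD].

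**Lemma 6.1.** Let $\rho,\bar\rho$ be admissible, of mass at most $A$, with $W,\bar W\le C_0/(1+|\lambda|)$. Suppose $\bar W$ is the image of $W$ under a map $(y,\lambda)\mapsto(y',\lambda')$ with
$$|\lambda'-\lambda|\le d,\qquad|y'-y|\le d(1+|\lambda|).$$
Then $|Y(x,\lambda)-\bar Y(\bar x,\lambda)|\le C(d+|x-\bar x|)$.

*Proof.* Put
$$\mathcal G(g,W)(\lambda)=\tfrac12\int\varphi(\lambda-\mu)\operatorname{sgn}(g(\mu)-y)\,W(y,\mu)\,dy\,d\mu .$$
The bounded Lipschitz function $g=Y(x,\cdot)$ satisfies $g=x+\mathcal G(g,W)$. Likewise $\bar g=\bar Y(\bar x,\cdot)$ satisfies $\bar g=\bar x+\mathcal G(\bar g,\bar W)$.

We have $\|\mathcal G(g,\bar W)-\mathcal G(\bar g,\bar W)\|_\infty\le q\|g-\bar g\|_\infty$, where
$$q=\sup_\lambda\int\varphi(\lambda-\mu)\min\Big(\frac1{2\pi},\frac{C_0}{1+|\mu|}\Big)d\mu<1 .\tag{6.2}$$
The inequality $q<1$ holds because the integral is less than $1$, is continuous in $\lambda$, and vanishes at infinity.

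Next, write $\mathcal G(g,\bar W)$ as an integral against $W$ and compare it with $\mathcal G(g,W)$. The factor $\varphi$ changes by at most $Cd$. The sign changes only where $|y-g(\mu)|\le Cd(1+|\mu|)$. For each $\mu$, the integral of $W(\cdot,\mu)$ over that set is at most $Cd$. So $\|\mathcal G(g,W)-\mathcal G(g,\bar W)\|_\infty\le Cd$.

Together these bounds give $(1-q)\|g-\bar g\|_\infty\le|x-\bar x|+Cd$. ∎

**Lemma 6.2.** There is at most one free solution.

*Proof.* Given two free solutions, let $d(t)=\sup|\Phi_t-\bar\Phi_t|$, which is bounded. Lemma 6.1, applied to $\bar\Phi_t\Phi_t^{-1}$, gives $\|Y_t-\bar Y_t\|_\infty\le Cd(t)$. Hence also $\|X_t-\bar X_t\|_\infty\le Cd(t)$.

So $\rho_t$ and $\bar\rho_t$ are images of $W_0$ under maps at uniform distance at most $Cd(t)$. Since the kernel of $\beta$ is Lipschitz, $\|b_t[\rho_t]-b_t[\bar\rho_t]\|_\infty\le Cd(t)$. Thus $d(t)\le C\int_0^td(t')\,dt'$, and $d=0$. ∎

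**Lemma 6.3.** A free solution that is defined for every $t$, with $W_t$ the image of $W_0$ under $\Phi_t$, is a solution of (1.2). Conversely, every solution of (1.2) with initial value $\rho_0$ is a free solution.

*Proof.* We first record two facts about the conservation law
$$\partial_t\rho+\partial_x(u\rho)-V'\partial_\lambda\rho=0,\qquad j=u\rho\in L^1 .\tag{6.3}$$

(i) If (6.3) holds, then mass is conserved and, in distributions,
$$\partial_tY=-\varphi*j+\tfrac12\int\operatorname{sgn}(x-x')V'(x')\varphi'(\lambda-\mu)\,d\rho=-\varphi*j+\beta+V'\partial_\lambda Y.\tag{6.4}$$
To see this, test (6.3) with $\frac12\operatorname{sgn}(x-x')\varphi(\lambda-\mu)$, smeared in $(t,x,\lambda)$. Bounded test functions with bounded derivatives are allowed because $\rho,j\in L^1$.

(ii) If $Y$ is Lipschitz in $(t,x,\lambda)$, then $(t,x,\lambda)\mapsto(t,Y,\lambda)$ is bi-Lipschitz. Composing test functions with this map shows that (6.3) is equivalent to
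$$\partial_tW+\partial_y(\tilde uW)-\partial_\lambda(V'(X)W)=0,\qquad\tilde u=\partial_tY+u\,\partial_xY-V'\partial_\lambda Y,$$
with $\tilde u$ evaluated at $x=X$.

When (6.3) holds and $Y$ is Lipschitz, (6.4) gives $\tilde u=\beta+u(1+\varphi*\rho)-\varphi*j$. So $\tilde u=\lambda+\beta$ holds $\rho$-almost everywhere if and only if the second relation in (1.2) holds.

Now take a free solution as in the statement. Apply Lemma 6.1 to $\Phi_{t'}\Phi_t^{-1}$, with $d=C|t-t'|$. It shows that $Y$ is Lipschitz in $(t,x,\lambda)$. Hence $\rho_t$ is narrowly continuous and $\rho\le C/(1+|\lambda|)$. Define $u$ by requiring $\tilde u=\lambda+\beta$. Then $|u|\le C(1+|\lambda|)$. Since $\int|\lambda|\rho_t$ stays bounded, $(1+|\lambda|)\rho$ and $j$ lie in $L^1\cap L^\infty$. By (ii), (6.3) holds, and therefore (1.2) holds.

Conversely, take a solution of (1.2). Its second relation shows that $j=u\rho$ for some $u$. Both $\rho$ and $j$ are bounded, so (6.4) and $\partial_xY=1+\varphi*\rho$ show that $Y$ is Lipschitz. Then (ii) gives (6.1). ∎

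## 7. Proof of Theorem 1

We use the following result.

**Superposition principle** [AT, Theorem 7.1]. *Let $(P_t)$ be a weakly continuous family of probability measures on $\mathbb R^\infty$. Suppose it solves the continuity equation, tested on smooth cylindrical functions, for a Borel vector field whose components are each $P_t\,dt$-integrable. Then the $P_t$ are the time marginals of a probability measure concentrated on continuous integral curves of the field.*

**Tightness.** The initial sequence is tight, as one sees by taking half-lines $I$ in the definition of a profile. By Proposition 4.1 and Corollary 5.2, $\rho_0$ is admissible and $\int\lambda^2\rho_0<\infty$.

Let $v_t=L\sum_jV(t,x_j/L)$. Under (1.1), the standard energy and continuity identities give
$$\Big|\frac d{dt}\langle H+v_t/L\rangle_t\Big|\le N\|\partial_tV\|_\infty,\qquad\Big|\frac d{dt}\Big\langle\sum_j\chi(x_j/L)\Big\rangle_t\Big|\le\|\chi'\|_\infty\big(2N\langle H\rangle_t\big)^{1/2}.$$
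The first bound gives $\langle H\rangle_t\le CL$. In the second, take $0\le\chi\le1$ equal to $0$ on $[-R,R]$ and to $1$ outside $[-2R,2R]$, with $|\chi'|\le2/R$. This shows that $(\Gamma_L(t))$ is tight for every $t$.

**The limiting evolution.** For $\zeta=(\kappa,s)$ let $\zeta^t=(\kappa,s-t\kappa)$. By the Plancherel theorem,
$$e^{-iLtH}O(\zeta_1,\dots,\zeta_m)e^{iLtH}=O(\zeta_1^t,\dots,\zeta^t_m).$$
Therefore
$$\frac d{dt}\big\langle O(\zeta_1^t,\dots,\zeta_m^t)\big\rangle_t=\big\langle i[v_t,O(\zeta_1^t,\dots,\zeta_m^t)]\big\rangle_t .\tag{7.1}$$
The right side is bounded by Proposition 5.1. So every subsequence has a further subsequence along which these expectations converge for all $t$, all $m$ and all $\zeta_a\in\mathbb Q^2$. Fix such a subsequence.

For admissible $\rho$ of mass at most $A$, let
$$Z(t,\rho)=\big(\hat W[\rho](\zeta^t)\big)_{\zeta\in\mathbb Q^2}\in\mathbb C^{\mathbb Q^2}\cong\mathbb R^\infty .$$
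The coordinates are bounded by $A$, and $Z^{-\zeta}=\overline{Z^\zeta}$. By Corollary 5.2, the Borel map $(t,\rho)\mapsto(t,Z(t,\rho))$ is injective. So it has a Borel image and a Borel inverse.

By (5.1), all subsequential limits of $\Gamma_L(t)$ give $Z(t,\rho)$ the same moments. These limits therefore have the same law. Thus $\Gamma_L(t)$ converges in the sense of (4.1) for every $t$. Let $P_t$ be the law of $Z(t,\rho)$ under the limit.

Define a vector field whose $\zeta$-component at $(t,Z(t,\rho))$ is $R(\zeta^t)$, computed from $\rho$ and $V(t,\cdot)$. Set it to zero off the image. Each component is bounded.

Integrate (7.1) in time and pass to the limit using (5.1) and (5.2). This shows that $P_t$ is weakly continuous and solves the continuity equation for this field, tested on polynomials. Since the coordinates are bounded, approximation in $C^1$ extends the equation to smooth cylindrical functions.

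**The limit is deterministic.** The superposition principle gives a random integral curve $Z_t$ with marginals $P_t$, starting at $Z(0,\rho_0)$. By Fubini's theorem, almost surely $Z_t=Z(t,\rho_t)$ for almost every $t$, with $\rho_t$ admissible. For those $t$,
$$\hat W_t(\zeta^t)=\hat W_0(\zeta)+\int_0^tR_{t'}(\zeta^{t'})\,dt' .$$
This holds for rational $\zeta$, and by continuity for all $\zeta$. It is the Fourier transform of (6.1), so $(\rho_t)$ is a free solution.

By Lemma 6.2, any two such curves agree for almost every $t$, and by continuity for every $t$. So each $P_t$ is a point mass. Hence $\Gamma_L(t)$ converges to a deterministic admissible profile $\rho_t$ for every $t$.

By continuity of $Z_t$, the measure $W_t$ is the image of $W_0$ under $\Phi_t$ for every $t$. By Lemmas 6.2 and 6.3, $(\rho_t)$ is the unique solution of (1.2). The limit does not depend on the subsequence, so $\Gamma_L(t)$ has profile $\rho_t$. ∎

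**Remark.** If $V=0$, then $R=0$ and Section 6 is not needed to identify the limit. Without the assumption $\lambda\rho_0\in L^\infty$, the states $\Gamma_L(t)$ still have a profile. It is determined by $W_t(y,\lambda)=W_0(y-t\lambda,\lambda)$.

## 8. Proof of Theorem 2

Let $h(u)=-u\log u-(1-u)\log(1-u)$, and let $S$ be the von Neumann entropy. For admissible $\rho$ put
$$\mathcal S(\rho)=\int\rho_s\,h(\rho/\rho_s)=\frac1{2\pi}\int h(2\pi W),\qquad\mathcal F(\rho)=\int\big(\tfrac12\lambda^2+V_0\big)\rho-T\mathcal S(\rho).$$
The two expressions for $\mathcal S$ agree by (5.6).

### Step 1. The Yang–Yang profile is the unique minimizer

As in [YY], iterate the first equation in (1.3), starting from $\lambda^2/2-\nu$. The iteration map preserves order, and the iterates decrease.

They stay above $\lambda^2/2-M$ for large $M$. Indeed, the function $g$ associated with $\lambda^2/2-M$ satisfies
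$$\frac{\varphi*g}{2\pi}\le T\log2+M-\frac1{2\pi}\int\min(\mu^2/2,M)\,\varphi(\mu)\,d\mu\le M-\nu ,$$
because the integral diverges as $M\to\infty$. So the iterates converge to a solution $\varepsilon^\nu$, which is nonincreasing in $\nu$.

For $\nu\le\nu_0$ it follows that $\varepsilon^\nu\ge\lambda^2/2-\nu-C$. The linear equation for $\rho^\nu_s$ is a contraction, as in (6.2). Thus $\rho^{\rm eq}$ is well defined, and
$$\rho^{\rm eq}\le Ce^{-(\lambda^2/2+V_0)/(T+1)} .\tag{8.1}$$

Take $\varepsilon$ and $g$ at $\nu=\nu_0-V_0(x)$. Let $\rho$ be admissible with $\int(\lambda^2+V_0)\rho<\infty$, and put $n=\rho/\rho_s$. Then (1.3) gives
$$\mathcal F(\rho)-\nu_0\int\rho=\int\rho_s\,\big(\varepsilon n-Th(n)+g\big)-\frac1{2\pi}\int g .$$
The bracket is nonnegative. It vanishes almost everywhere exactly when $n$ is the occupation in (1.3). At $T=0$ this uses that $\varepsilon$ is real analytic in $\lambda$ and not identically zero.

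The occupation determines $\rho$, again by the contraction. So $\rho^{\rm eq}$ is the unique minimizer of $\mathcal F$ among admissible profiles with its mass.

### Step 2. Trial states

First let $\rho$ be admissible and compactly supported, with $\operatorname{ess\,sup}2\pi W<1$. Let $N_L/L\to\int\rho$.

Take $\eta>0$ with $(1+\eta)\operatorname{ess\,sup}2\pi W<1$. Choose a smooth real function $f_0$, supported in $[0,1+\eta]$, with $\sum_{k\in\mathbb Z}f_0(u+k)^2=1$. With $\ell=\sqrt L$, the functions
$$\ell^{-1/2}f_0\big(x/\ell-(1+\eta)a\big)\,e^{2\pi ibx/\ell},\qquad a,b\in\mathbb Z,$$
are orthonormal. Label them by $z=((1+\eta)a/\ell,\,2\pi b/\ell)$. The labels form a lattice of density $L/(2\pi(1+\eta))$. On each function, $E(\zeta)$ acts as multiplication by $e^{i\zeta\cdot z}$, up to an error $O(L^{-1/2})$ in norm.

Tile the plane by squares $Q$ of side $L^{-1/4}$. In each square that meets the support of $W$, choose uniformly and independently a set of
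$$N_Q=N\,W(Q)/W(\mathbb R^2)+O(1)$$
labels, with $\sum_Q N_Q=N$. Let $f$ be the resulting Slater determinant. Let $\Gamma_L$ be the mixture of the states $\psi=\mathcal B^*f$.

*Energy and entropy.* We have $\langle H\rangle/L\to\int\frac12\lambda^2\rho$. Stirling's formula and the concavity of $h$ give
$$\liminf S(\Gamma_L)/L\ge\frac1{2\pi(1+\eta)}\int h\big(2\pi(1+\eta)W\big).$$
The right side tends to $\mathcal S(\rho)$ as $\eta\to0$.

*Positions.* Let $G=\sum_jx_j^{2k}$. By Lemma 2.1(a), $1_{G<u}\tilde\psi$ depends only on $1_{G<u}\psi$. So $\|1_{G<u}\tilde\psi\|^2\le N!\,\|1_{G<u}\psi\|^2$ for every $u$. Hence
$$\langle\psi,G\psi\rangle\le\frac{\langle\tilde\psi,G\tilde\psi\rangle}{N!}=\sum_j\big\|(x_j-\partial_j\Theta(p))^kf\big\|^2\le C_kL^{2k+1}.$$
The last step uses that $f$ is supported where all $|x_j|\le CL$, and that each derivative $\partial_j^i\Theta$ with $i\ge1$ is $O(N)$. So $(\Gamma_L)$ is tight and $V_0$ is uniformly integrable.

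*Profile.* In a Slater determinant, $\sum_jE_j(\zeta)$ has variance at most $N$. Hence
$$\Big\|\Big(L^{-1}\sum_jE_j(\zeta)-\hat W(\zeta)\Big)f\Big\|\to0$$
uniformly over the choices of labels. So $\langle O(\zeta_1,\dots,\zeta_m)\rangle\to\prod_a\hat W(\zeta_a)$. By (5.1) and Corollary 5.2, $(\Gamma_L)$ has profile $\rho$.

*General profiles.* For a general admissible $\rho\neq0$, put
$$\rho_k=(1-1/k)\,\rho\,1_{E_k\times[-R_k,R_k]}.$$
Here $E_k$ is the set of $|x|\le R_k$ such that $\int\rho\,d\lambda\le R_k$ and $\int_{|\lambda|>R_k}\rho\,d\lambda\le c/(4k)$. Since $\varphi\le2/c$,
$$2\pi\rho_k\le1-\frac1{2k}+\varphi*\rho_k,\qquad\varphi*\rho_k\le2R_k/c .$$
So $\rho_k$ is of the type already treated.

If $R_k$ grows fast enough, then $\rho_k\to\rho$ in $L^1$. Fatou's lemma then gives $\liminf\mathcal S(\rho_k)\ge\mathcal S(\rho)$. Dilate $x$ by a factor tending to $1$, so that $\rho_k$ has the same mass as $\rho$.

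Now let $k\to\infty$ and $\eta\to0$ slowly with $L$. Such a diagonal choice exists because tightness and (4.1) can be tested on countably many observables. This proves (a).

For $\rho=\rho^{\rm eq}$, the bound (8.1) gives convergence of the energies. So we obtain $N_L$-particle trial states with free energy at most $L\mathcal F(\rho^{\rm eq})+o(L)$.

### Step 3. An upper bound on the entropy

**Claim.** If $\langle H+\sum_j|x_j|/L\rangle\le CL$ and $\Gamma_L\to\rho$, then $\limsup S(\Gamma_L)/L\le\mathbb E\,\mathcal S(\rho)$.

*A basis.* Work with the fermionic state $\mathcal B\Gamma_L\mathcal B^*$. Let $\delta=L^{-1/2}$, and divide the momentum axis into boxes by a grid $a_0+\delta\mathbb Z$. By averaging over $a_0$, we can choose it so that
$$\big\langle(\delta/\operatorname{dist}(p_1,{\rm grid}))^{1/2}\big\rangle\le3 .\tag{8.2}$$
Take the orthonormal basis whose Fourier transforms are $\delta^{-1/2}e^{-2\pi iap/\delta}$ on the $b$-th box and zero elsewhere. Label it by $z=(2\pi a/(\delta L),\,a_0+b\delta)$. The labels form a lattice of density $L/2\pi$.

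Measure all occupation numbers in this basis. Then $S(\Gamma_L)$ is at most the Shannon entropy of the outcome. Let $W^L$ be $L^{-1}$ times the counting measure of the occupied labels.

*The law of $W^L$.* Let $E'(\zeta)$ be the one-particle unitary that multiplies the basis vector labelled $z$ by $e^{i\zeta\cdot z}$. The operator $E(\kappa,0)$ translates momentum by $\kappa/L$. The operator $E'(\kappa,0)$ does the same cyclically within each box. So they agree on functions with momenta farther than $|\kappa|/L$ from the grid. Also $\|E'(0,s)-E(0,s)\|\le|s|\delta$. By (8.2),
$$\big\langle|E_1'(\zeta)-E_1(\zeta)|^2\big\rangle^{1/2}\le C(|\kappa|\delta)^{1/4}+|s|\delta+|\kappa s|/L .\tag{8.3}$$
Telescoping over distinct particles gives
$$\mathbb E\prod_a\hat W^L(\zeta_a)=\langle O(\zeta_1,\dots,\zeta_m)\rangle+o(1).$$

By (5.5), $\|O((\kappa,0))-T_1(e^{i\kappa\xi},0)\|\le C|\kappa|$ for $|\kappa|\le1$. Together with (8.3) and the position bound, this gives
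$$\mathbb E\int(1-\cos\kappa y)\,dW^L\le C|\kappa|^{1/4}.$$
Average over $\kappa$, and use the energy bound for the $\lambda$ direction. We obtain
$$\mathbb E\,W^L(|z|>R)\le CR^{-1/4}\qquad(R\ge1).$$
So $W^L$ is tight, and by (5.1) it converges in law to $W[\rho]$.

*Counting.* A family of $M$ binary variables with expected sum at most $n\le M$ has entropy at most $n\log(eM/n)$. The shell $2^k<|z|\le2^{k+1}$ contains at most $CL4^k$ labels, and its expected occupation is at most $CL2^{-k/4}$. So it contributes at most $CL(k+1)2^{-k/4}$. The labels outside $[-R,R]^2$ therefore contribute at most $\epsilon_RL$, where $\epsilon_R\to0$ as $R\to\infty$.

Tile $[-R,R]^2$ by finitely many squares $Q$, and condition on the number of occupied labels in each. These numbers have entropy $O(\log L)$. Using $\binom Mn\le e^{Mh(n/M)}$, we obtain
$$\limsup\frac{S(\Gamma_L)}L\le\epsilon_R+\mathbb E\sum_Q\frac{|Q|}{2\pi}\,h\Big(\frac{2\pi W(Q)}{|Q|}\Big).$$
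Refine the tiling, using Lebesgue differentiation and dominated convergence. Then let $R\to\infty$. This proves the claim.

### Step 4. Conclusion

Let $\Gamma_L$ be the Gibbs or ground state, and let $\mathcal E_L=\langle H+\sum_j V_0(x_j/L)\rangle$. By Step 2 and the variational principle,
$$\mathcal E_L-TS(\Gamma_L)\le L\mathcal F(\rho^{\rm eq})+o(L).\tag{8.4}$$

If $T>0$, compare with free bosons at temperature $2T$. The partition function at that temperature is at most
$$2^N\exp\big(\operatorname{Tr}e^{-(p^2/2+V_0(x/L))/(2T)}\big)\le e^{CL},$$
by the Golden–Thompson inequality. So $\mathcal E_L-2TS(\Gamma_L)\ge-CL$. With (8.4) this gives $\mathcal E_L\le CL$. At $T=0$ the same bound is immediate. Hence $(\Gamma_L)$ is tight.

Let $\rho$ be any subsequential limit. It is almost surely admissible and has the same mass as $\rho^{\rm eq}$. Proposition 4.1, with (4.1) applied to truncations of $V_0$, gives
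$$\mathbb E\int\big(\tfrac12\lambda^2+V_0\big)\,d\rho\le\liminf\mathcal E_L/L .$$
Together with Step 3 and (8.4), this yields $\mathbb E\,\mathcal F(\rho)\le\mathcal F(\rho^{\rm eq})$. By Step 1, $\rho=\rho^{\rm eq}$ almost surely. Finally, $\lambda\rho^{\rm eq}$ is bounded by (8.1). ∎

## References

[AN] A. Aggarwal, M. Nicoletti, *Hydrodynamic limit of the Toda lattice*, arXiv:2611.23805.

[AT] L. Ambrosio, D. Trevisan, *Well-posedness of Lagrangian flows and continuity equations in metric measure spaces*, Anal. PDE 7 (2014).

[BCDF] B. Bertini, M. Collura, J. De Nardis, M. Fagotti, *Transport in out-of-equilibrium XXZ chains: exact profiles of charges and currents*, Phys. Rev. Lett. 117 (2016), 207201.

[BDS] C. Boldrighini, R. Dobrushin, Yu. Sukhov, *One-dimensional hard rod caricature of hydrodynamics*, J. Stat. Phys. 31 (1983).

[BE] V. Bulchandani, F. Essler, *Microscopically exact transport equation for the quantum Calogero model*, arXiv:2609.03018.

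[CDY] O. Castro-Alvaredo, B. Doyon, T. Yoshimura, *Emergent hydrodynamics in integrable quantum systems out of equilibrium*, Phys. Rev. X 6 (2016), 041065.

[CS] D. Croydon, M. Sasada, *Generalized hydrodynamic limit for the box-ball system*, Commun. Math. Phys. 383 (2021).

[DH] B. Doyon, F. Hübner, *Towards an ab initio derivation of generalised hydrodynamics from a gas of interacting wave packets*, arXiv:2307.09307.

[DLP] T. Dorlas, J. Lewis, J. Pulé, *The Yang–Yang thermodynamic formalism and large deviations*, Commun. Math. Phys. 124 (1989).

[DSY] B. Doyon, H. Spohn, T. Yoshimura, *A geometric viewpoint on generalized hydrodynamics*, Nucl. Phys. B 926 (2018).

[DY] B. Doyon, T. Yoshimura, *A note on generalized hydrodynamics: inhomogeneous fields and other concepts*, SciPost Phys. 2 (2017), 014.

[G] M. Gaudin, *Bose gas in one dimension, I and II*, J. Math. Phys. 12 (1971).

[HD] F. Hübner, B. Doyon, *Existence and uniqueness of solutions to the generalized hydrodynamics equation*, arXiv:2411.04922.

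[HO] G. Heckman, E. Opdam, *Yang's system of particles and Hecke algebras*, Ann. of Math. 145 (1997).

[LL] E. Lieb, W. Liniger, *Exact analysis of an interacting Bose gas. I*, Phys. Rev. 130 (1963).

[NY] B. Nachtergaele, H.-T. Yau, *Derivation of the Euler equations from quantum dynamics*, Commun. Math. Phys. 243 (2003).

[PS] M. Porta, H. P. Singh, *Large scale response of gapless 1d and quasi-1d systems*, arXiv:2411.04023.

[PSS] M. Porta, G. Scola, H. P. Singh, *Large scale dynamical response of interacting 1d Fermi systems*, arXiv:2509.08665.

[SBDD] M. Schemmer, I. Bouchoule, B. Doyon, J. Dubail, *Generalized hydrodynamics on an atom chip*, Phys. Rev. Lett. 122 (2019), 090601.

[TW] C. Tracy, H. Widom, *The dynamics of the one-dimensional delta-function Bose gas*, arXiv:0808.2491.

[YY] C. N. Yang, C. P. Yang, *Thermodynamics of a one-dimensional system of bosons with repulsive delta-function interaction*, J. Math. Phys. 10 (1969).
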